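\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ff}{\mathfrak f}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\bf\Large On the uniqueness of H\"older solutions of Vlasov equations beyond the Coulomb singularity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract.} We consider the Vlasov equation in dimension $d\ge2$ with the attractive or repulsive force $\pm x/|x|^{d+a}$, $0<a<1$. For every $s<a$ we construct a nonnegative, compactly supported datum of class $C^s$ from which two different solutions start. Both remain in $C^s$ and conserve the energy, and there is no external force. For $s>a$ such solutions are unique. In particular, the uniqueness theorem for bounded, compactly supported solutions of the Vlasov--Poisson system fails for each of these forces.

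\medskip\noindent
{\bf Keywords.} Vlasov--Riesz system; non-uniqueness; H\"older regularity; cascade of instabilities.

\section{Introduction}

Uniqueness for a Vlasov equation depends on the regularity of the self-consistent field. For the Coulomb force, a bounded density generates a log-Lipschitz field, and this is enough. Bounded, compactly supported solutions are unique by results of Robert \cite{Ro} and Loeper \cite{Lo}, later extended to slightly unbounded densities \cite{Mi,CISS}.

More singular forces lead to the Vlasov--Riesz systems. Smooth data give unique local solutions \cite{CJ}, and in the plane some of these equations have been derived from particle systems \cite{DJ,NN}. Weak solutions are obtained by compactness, as in \cite{Ar}. Their field is only H\"older continuous, so the Coulomb argument does not apply, and it is natural to ask whether uniqueness really fails. To our knowledge this was open for bounded data. The closest negative results that we know concern measure data in one dimension \cite{MMZ}, ill-posedness for much more singular interactions \cite{HN}, and other equations, such as the forced Euler equation \cite{Vi} and the Boltzmann equation \cite{OA}. We answer the question for the whole range between the Coulomb and the Manev singularity, and we find the H\"older exponent at which the answer changes.

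Several ingredients have a history. The picture of an error that climbs through infinitely many scales in finite time is due to Lorenz \cite{Lz}. Superpositions of infinitely many localized unstable solutions appear in \cite{BL}. Fast particles are used to prescribe a Vlasov field in control theory \cite{Gl}. Our amplifier is a horseshoe of a strongly kicked map, as in \cite{AA}. Time slices with thresholds that are powers of one another are used in \cite{PS} to control chains of influence.

Section \ref{sec:main} contains the results and an informal account of the mechanism. The construction occupies Section \ref{sec:proof}. An elementary lemma and the uniqueness theorem are proved in the Appendix.

\subsection{Vlasov--Riesz systems}

Fix $d\ge2$, $0<a<1$, $\sigma=\pm1$, and put $p=d+a$. The system is
\begin{equation}\label{VR}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho_f,\qquad \rho_f=\int f\,dv,\qquad K(x)=\sigma\frac{x}{|x|^{p}} .
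\end{equation}
The Coulomb case would be $a=0$. A \emph{weak solution} is a bounded, compactly supported function on $[0,T]\times\R^{2d}$ that satisfies \eqref{VR} and the initial condition in the sense of distributions.

For functions supported in a fixed ball, the usual estimates for Riesz potentials give
\begin{equation}\label{pot}
\|K*g\|_\infty\lesssim\|g\|_\infty,\qquad \|K*g\|_{C^1}\lesssim\|g\|_{C^\beta}\ \ (\beta>a),\qquad \|K*g\|_{C^{1,1-a}}\lesssim\|g\|_{C^1}.
\end{equation}
With \eqref{pot}, the classical iteration for the Vlasov--Poisson system \cite{Re} applies unchanged. A datum in $C^1_c$ has a unique local $C^1$ solution, which continues as long as $\nabla E$ stays bounded. On each compact interval of existence, nearby data in $C^1_c$ have solutions too, and the fields (in $C^1_x$) and trajectories depend continuously on the data.

\section{Main results}\label{sec:main}

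\begin{thm}\label{thm}
Let $0<s<a$ and $\delta>0$. There are $T>0$ and two continuous, nonnegative weak solutions $f,\tilde f$ of \eqref{VR} on $[0,T]$ such that
\[
f(0)=\tilde f(0),\qquad f(T)\neq\tilde f(T),\qquad \sup_{t\le T}\big(\|f(t)\|_{C^s}+\|\tilde f(t)\|_{C^s}\big)\le\delta .
\]
Both are uniform limits of $C^1$ solutions with a common compact support. In particular, they conserve the energy and all $L^q$ norms.
\end{thm}

The range of $s$ cannot be enlarged, except possibly to its endpoint.

\begin{thm}\label{thm2}
Let $a<s\le1$. Two weak solutions in $L^\infty(0,T;C^s(\R^{2d}))$ with the same initial datum coincide.
\end{thm}

Together with \cite{Ro,Lo}, Theorem \ref{thm} shows that the Coulomb force is the borderline case.

\begin{cor}
Let $d=3$ and $0\le a<1$. Nonnegative weak solutions of \eqref{VR} are determined by their initial data if and only if $a=0$.
\end{cor}

We do not treat the endpoint $s=a$. Nor do we treat $a\ge1$, which includes the Manev force and the flat galaxy model.

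\subsection{A heuristic picture}

This subsection is not used in the proofs. A beam of fast particles, modulated on a length $\ell$, can have amplitude $\ell^s$ without leaving $C^s$. Where it is focused, it creates a field gradient of order $\ell^{s-a}$, which is large if $s<a$. By pulsing the beam, we kick slow particles at the focus and make them follow a horseshoe. In a very short time their displacements are multiplied by $G=\ell^{-M}$, where $M$ is as large as we like.

The slow particles that remain on the horseshoe fill stripes of width about $1/G$. We place on these stripes a faint \emph{cloud} of amplitude $G^{-(1+a)/2}$. It is small in $C^\beta$ for some $\beta>a$, so its own field is harmless. If the cloud is displaced by $\epsilon$, its dipole moment after the kicks changes by about $G^{(1-a)/2}\epsilon$, up to a power of $\ell$ that does not depend on $M$. This change displaces a second, larger cloud, which is kicked a little later, and so on. With stages accumulating at $t=0$, arbitrarily small perturbations reach a fixed size.

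The main difficulty is that the beams also respond to the perturbation, and their response could cancel the signal. We keep the beams away from all the clouds, and we put consecutive clouds so close together that the direct signal dominates.

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

We first build a $C^1$ solution with finitely many stages (Sections \ref{s1}--\ref{s3}). Then we perturb its earliest stage and follow the perturbation (Sections \ref{s4}--\ref{s5}). Finally, we let the number of stages diverge. We write $x=(x_1,x')$, with $x'=(x_2,x'')$, and similarly for other vectors.

\subsection{Scales and profiles}\label{s1}

Put
\[
\beta=\frac{1+3a}4,\quad M=\frac{40d}{1-a},\quad Q=\frac{8M}{1-a},\quad \nu=\frac1Q,\quad \ka=\frac{\min\{a-s,\,a\nu\}}{100}.
\]
The stages have indices $k_0\le k\le n$, and stage $k$ uses the scales
\[
\ell_k=e^{-(1+\nu)^k},\quad r_k=\ell_k^{1-\nu},\quad L_k=\ell_k^{1-\ka},\quad \gamma_k=\ell_k^{-\ka},\quad \alpha_k=\ell_k^{M(1+a)/2},\quad \vartheta_k=\ell_k^{a\ka/2}.
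\]
We drop the index $k$ when it is fixed. Note that
\begin{equation}\label{alpha}
\alpha\le\ell^{20d},\qquad \alpha\,\ell^{-(M+2)\beta}\le\ell^{10d-2},\qquad \alpha\,\ell^{-(M+2)a}\le\ell^{20d-2}.
\end{equation}
A large constant $A$ is fixed below, and then $k_0$ is taken large. Implicit constants may depend on $d,a,s,A$, but not on $k_0,k,n$. The symbol $o(1)$ refers to $k_0\to\infty$, uniformly in $k$ and $n$. Powers of $k$ or of $\log(1/\ell_k)$ are smaller than any fixed negative power of $\ell_k$.

\medskip\noindent\emph{The kick.} Let $H_0$ be an even smooth probability density supported in $[-\frac1{10},\frac1{10}]$, and let $H(\xi)=\sum_{j=-N}^{N-1}H_0(\xi-j-\frac12)$. The density $H(x_1)$, a stack of parallel sheets, generates the field $\varphi(x_1)e_1$, where
\[
\varphi(\xi)=\sigma c\int \operatorname{sgn}(\xi-\xi_*)\,|\xi-\xi_*|^{-a}H(\xi_*)\,d\xi_*,\qquad c=c(a,d)>0 .
\]
Since $\sum_j j^{-1-a}<\infty$, there are $c_1,c_2>0$, depending only on $a$ and $d$, such that
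\[
c_1\le-\sigma\varphi'(\xi)\le c_2\qquad\text{if }|\xi|\le N,\ \dist(\xi,\Z)\le\tfrac14 .
\]
Put $R=\lfloor c_1A/100\rfloor$. At an integer $j$, the contributions of the sheets cancel in pairs, except for $2|j|$ distant ones. So we can fix $N>R+1$ such that $|\varphi(j)|\le c_1/100$ for $|j|\le R$. Also $\varphi(0)=0$.

On points $\zeta=(\xi,w)\in\R^{2d}$ define
\[
\Psi(\xi,w)=(\xi+w^+,w^+),\qquad w^+=w+A\varphi(\xi_1)e_1 .
\]
Let $\mathcal L_\theta$ be the linear map obtained by replacing $\varphi(\xi_1)$ by $\theta\xi_1$, always with $c_1\le-\sigma\theta\le c_2$. Consider the cone $\mathcal C=\{|w_1|\le2|\xi_1|,\ |\xi'|+|w'|\le|\xi_1|\}$.

Inspection gives a constant $C_0=C_0(a,d)$ with the following properties for large $A$. First, $2R+1\ge A/C_0$. Second, if $\zeta^+=\mathcal L_\theta\zeta+o(|\zeta|)$, then $|\zeta|/(C_0A)\le|\zeta^+|\le C_0A|\zeta|$. Third, if moreover $0\neq\zeta\in\mathcal C$, then
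\begin{equation}\label{cone}
\zeta^+\in\mathcal C,\qquad \frac A{C_0}\le-\sigma\frac{\xi_1^+}{\xi_1}\le C_0A,\qquad \frac12\le\frac{w_1^+}{\xi_1^+}\le2 .
\end{equation}
The number of kicks in stage $k$ is $m=\lceil M\log(1/\ell)/\log A\rceil$. We fix $A$ so large that, for large $k$,
\begin{equation}\label{m}
\ell^{-M}\le A^m\le A\,\ell^{-M},\qquad C_0^{2m}\le\ell^{-\ka/10}.
\end{equation}

\medskip\noindent\emph{Times.} Put $T=\eps=1/k_0$, $t_k=1/k$ for $k<n$, and $t_n=0$. Stage $k<n$ takes place in $I_k=[t_{k+1},t_k]$. Its kicks occur at the end of this interval. Let
\[
\tau_i=t_k-\frac{m-i}{\gamma}\quad(0\le i\le m),\qquad J_k=\bigcup_{i<m}[\tau_i,\tau_i+3\ell^{2\ka}],\qquad \eta_k(t)=\sum_{i<m}\eta\Big(\frac{t-\tau_i}{\ell^{2\ka}}\Big),
\]
where $\eta$ is a smooth probability density supported in $[1,2]$. We want to produce the field
\[
F_k(t,y)=A\,\ell^{1-3\ka}\,\eta_k(t)\,\varphi(y_1/\ell)\,e_1
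\]
in the gaps between the sheets, that is, in
\[
\mathcal G_k=\big\{|y_1|\le(R+1)\ell,\ \dist(y_1/\ell,\Z)\le\tfrac14,\ |y'|\le2\ell\big\}.
\]

\subsection{Trajectories in a prescribed field}\label{s2}

Let $\mathcal K$ be the set of families of vector fields $(B_k)_{k_0\le k<n}$, $(P_k)_{k_0\le k\le n}$ on $[0,T]\times\R^d$ with the following properties.
\begin{itemize}
\item[(K1)] $|P_k|+|\nabla P_k|\le\ell$ and $|B_k|\le\ell^{1-7\ka}$.
\item[(K2)] $|B_k(t,y)-B_k(t,\tilde y)|\le\big(\ell^\ka+\ell^{-7\ka}\mathbf 1_{\{t\in J_k,\ |y|\le r/2\}}\big)|y-\tilde y|$ for all $t,y,\tilde y$.
\item[(K3)] For $t\in J_k$ and $y\in\mathcal G_k$,
\[
|B_k(t,y)-B_k(t,0)-F_k(t,y)|+\ell\,|\nabla B_k(t,y)-\nabla F_k(t,y)|\le\vartheta\,\ell^{1-3\ka}.
\]
\item[(K4)] The norms in $C^{1,1-a}_x$ and the Lipschitz constants in $t$ are at most $\mathcal N$.
\end{itemize}
Here $\mathcal N$ is a large number that depends on $n$. The set $\mathcal K$ is convex, and it is compact for local uniform convergence. It is not empty: take $P_k=0$, and let $B_k$ be $F_k$ cut off at a distance of order $\ell$.

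An element of $\mathcal K$ determines a field $E$ and centres $q_k$ through
\[
E(t,x)=\sum_kB_k(t,x-q_k(t))+\sum_kP_k(t,x),\qquad \ddot q_k=E(t,q_k),\quad q_k(0)=r_ke_1,\quad\dot q_k(0)=0 .
\]
This is a Lipschitz system of equations for the $q_k$. We have $|E|\lesssim\ell_{k_0}^{1-7\ka}$ and
\begin{equation}\label{Lam}
|E(t,x)-E(t,\tilde x)|\le\Lambda(t,x)|x-\tilde x|,\qquad \Lambda(t,x)=\eps+\sum_k\ell_k^{-7\ka}\mathbf 1_{\{t\in J_k,\ |x-q_k(t)|\le r_k/2\}} .
\end{equation}
Moreover,
\begin{equation}\label{centres}
q_j(t)-q_k(t)=r_j\,(e_1+o(1))\qquad(j<k).
\end{equation}
Indeed, as long as all these distances exceed $\frac34r_j$, the fields $B_i$ with $i<j$ and the fields $P_i$ contribute at most $\eps|q_j-q_k|$ to $\ddot q_j-\ddot q_k$. The fields $B_i$ with $i\ge j$ contribute $O(\ell_j^{1-7\ka})=o(r_j)$. A continuity argument gives \eqref{centres}.

Call a field $\tilde E$ \emph{admissible} if it is $C^1$ in $x$, piecewise continuous in $t$, bounded by $2\eps$, and satisfies \eqref{Lam} with $2\Lambda$ in place of $\Lambda$. Call a curve $X$ \emph{tame} on an interval if $\int\Lambda(t,X(t))\,dt\le2\eps$ there. This holds if $\Lambda=\eps$ along the curve. It also holds if $\dot X_2\ge1$, because the curve then spends a time $O(r_k)$ in the $k$-th ball.

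Suppose that $X$ is a tame trajectory of an admissible field $\tilde E$, and that $\tilde X$ solves $\ddot{\tilde X}=\tilde E(t,\tilde X)+\ff$. Write $\delta x,\delta v$ for their differences and $|\delta z|=|\delta x|+|\delta v|$. Gronwall's lemma gives, in both directions of time,
\begin{equation}\label{tame}
|\delta z(t)|\le2|\delta z(t')|+2\Big|\int_{t'}^t|\ff|\Big| .
\end{equation}

The first lemma says that a beam does not refocus.

\begin{lem}\label{beam}
Consider a compact family of trajectories of an admissible field. Assume that each of them, at some time $t_*\in\supp\eta_k$, is within $4L$ of $q_k$ and has velocity relative to $q_k$ within $\frac12$ of $2e_2$. Let $S(t)$ be the set they occupy in phase space.

(i) The set $\{v:(q_k(t)+y,v)\in S(t)\}$ has measure $\lesssim L/(L+|y|)$. It is empty if $t\notin J_k$ and $|y|\le\ell^{2\ka}/2$.

(ii) If $h$ is supported in $S(t)$ and $|h|\le\ell^{a-1-5\ka}$, then $|K*\rho_h|\lesssim\ell^{-6\ka}$. If $t\notin J_k$ or $|y|\ge r/4$, then $|K*\rho_h(q_k(t)+y)|\lesssim\ell^{2\ka}$.
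\end{lem}

\begin{proof}
The relative velocities $V$ stay within $\frac23$ of $2e_2$. Hence $V_2\ge\frac43$ and $|V|\le2V_2$, and the trajectories are tame. If $t\notin J_k$, then $|t-t_*|\ge\ell^{2\ka}$, which proves the second claim in (i).

Take two trajectories through the same point $q_k(t)+y$ at time $t$, with velocities $v,\tilde v$ such that $v_2=\tilde v_2$. By tameness, their difference satisfies
\[
|\delta x(t')-(t'-t)(v-\tilde v)|\lesssim\eps\,|t'-t|\,|v-\tilde v| .
\]
At the time $t_*$ of the first trajectory, the bound $|V|\le2V_2$ for the second gives $|\delta x(t_*)|\le CL+2|\delta x_2(t_*)|$. Therefore $|t-t_*|\,|v-\tilde v|\lesssim L$. Since $|y|\lesssim L+|t-t_*|$, each slice $\{v_2=\text{const}\}$ of the set in (i) has diameter $\lesssim L/(L+|y|)$. This proves (i).

For (ii), we have $|\rho_h(q_k+y)|\lesssim\ell^{a-6\ka}/(L+|y|)$. Use
\[
\int|y-z|^{1-p}\,(D+|z|)^{-1}\,dz\lesssim(D+|y|)^{-a}
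\]
with $D=L$, or with $D=\ell^{2\ka}$ if $t\notin J_k$, and recall that $a\nu\ge100\ka$.
\end{proof}

Near $q_k$ we use the coordinates
\[
\zeta=(\xi,w)=\Big(\frac{x-q_k}{\ell},\frac{v-\dot q_k}{\gamma\ell}\Big)
\]
and the sets $U_0\subset U$ defined by
\begin{align*}
U&=\{|\xi_1|\le R+\tfrac18,\ \dist(\xi_1,\Z)\le\tfrac18,\ |\xi_1-w_1|\le R+1,\ |\xi'|\le1,\ |w'|\le1\},\\
U_0&=\{|\xi_1|\le R+\tfrac19,\ \dist(\xi_1,\Z)\le\tfrac19,\ |\xi_1-w_1|\le R+\tfrac12,\ |\xi'|\le\tfrac12,\ |w'|\le\tfrac12\}.
\end{align*}

\begin{lem}\label{kick}
Let $X$ be a trajectory of $E$ with $\zeta(\tau_i)\in U$, $i<m$.

(i) On $[\tau_i,\tau_{i+1}]$ we have $|\zeta|\lesssim1$, and $X-q_k\in\mathcal G_k$ when $t\in J_k\cap[\tau_i,\tau_{i+1})$. Moreover, $\zeta(\tau_{i+1})=\Psi(\zeta(\tau_i))+O(\vartheta)$.

(ii) Let $\ddot{\tilde X}=E(t,\tilde X)+\ff$ and $|\tilde X-X|\le\ell^2$ on this interval, and put $u=(\delta x,\delta v/\gamma)$. Then $\sup|u|\lesssim|u(\tau_i)|+\gamma^{-2}\sup|\ff|$ and, for some $\theta$,
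\[
u(\tau_{i+1})=\mathcal L_\theta\, u(\tau_i)+O\big(\vartheta|u(\tau_i)|+\gamma^{-2}\sup|\ff|\big).
\]
The same bounds hold, with $\ff=0$, for the variational equation along $X$ or $\tilde X$. This remains true if $\nabla E$ is changed by at most $\eps$.
\end{lem}

\begin{proof}
Use the time $t'=\gamma(t-\tau_i)\in[0,1]$. For $t'\le3\ell^\ka$, and as long as $X-q_k\in\mathcal G_k$, (K3) gives
\[
\frac{d^2\xi}{dt'^2}=A\ell^{-\ka}\eta(t'\ell^{-\ka})\,\varphi(\xi_1)e_1+O(\vartheta\ell^{-\ka}).
\]
So $w$ stays bounded and $\xi$ moves by $O(\ell^\ka)$. The trajectory therefore remains well inside the gap, and $w$ changes by $A\varphi(\xi_1)e_1+O(\vartheta)$. For $t'>3\ell^\ka$, the acceleration is at most $\eps\gamma^{-2}|\xi|$. This proves (i).

In (ii), the segment from $X$ to $\tilde X$ lies in the gap during the pulse. The same computation applies to the difference, by the gradient bound in (K3). The number $\theta$ is an average of values of $\varphi'$ in the gap.
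\end{proof}

\subsection{The reference solution}\label{s3}

Given an element of $\mathcal K$, we now define functions that are constant along the trajectories of $E$.

\medskip\noindent\emph{Beams} ($k<n$). Suppose that a trajectory meets the hyperplane $\{(x-q_k)_2=0\}$ at time $t_*$, with relative position $y$ and relative velocity $V$. On this trajectory we set
\[
f^b_k=A\,\ell^{a-5\ka}\,\eta_k(t_*)\,H(y_1/\ell)\,\chi_1(y''/L)\,\psi(V_1/\ell^{2\ka},V').
\]
Here $\psi$ is a smooth probability density supported in $\{|V_1|\le1,\ |V'-2e_2|\le\frac13\}$. The cutoff $\chi_1$ equals $1$ on the unit ball and vanishes outside the ball of radius $2$; it is absent if $d=2$. A trajectory with such a velocity crosses the hyperplane only once, and transversally. On all other trajectories $f^b_k=0$.

\medskip\noindent\emph{Clouds.} Let $0\le\chi\le1$ be smooth, supported in $U$ and equal to $1$ on $U_0$. For $k<n$ put
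\[
f^c_k=\alpha\prod_{i=0}^m\chi(\zeta(\tau_i)).
\]
The last cloud, the \emph{seed}, has initial datum $\alpha_n\chi_0((x-r_ne_1)/\ell_n,v/\ell_n)$, where $0\le\chi_0\le1$ is a fixed bump function. Let $\mu_k=\int f^c_k$. The trajectories in the supports of these functions will be called \emph{particles}.

\begin{prop}\label{ref}
For some element of $\mathcal K$, the function $f=\sum f^b_k+\sum f^c_k$ is a $C^1$ solution of \eqref{VR} with field $E$. At all times it has the following properties.
\begin{itemize}
\item[(a)] $|f^b_k|+\ell|\nabla f^b_k|\lesssim\ell^{a-5\ka}$.
\item[(b)] $0\le f^c_k\le\alpha$ and $|\nabla f^c_k|\le\alpha\ell^{-M-2}$. The cloud lies within $O(L)$ of $(q_k,\dot q_k)$, and $\alpha\ell^{2d+1}\le\mu_k\le\alpha$.
\item[(c)] A particle of beam $k$ with crossing time $t_*$ is at distance $\gtrsim\ell_k+|t-t_*|$ from cloud $k$. It is at distance $\gtrsim r_{\min(j,k)}+|t-t_*|$ from cloud $j\neq k$.
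\end{itemize}
\end{prop}

\begin{proof}
We prove (a)--(c) for every element of $\mathcal K$, and then find a fixed point.

\emph{Step 1: the bounds.} Beam particles are tame, so the crossing data $(t_*,y,V)$ have bounded derivatives with respect to the state at any time. This gives (a).

By Lemma \ref{kick}, cloud $k$ is within $O(\gamma\ell)=O(L)$ of $(q_k,\dot q_k)$ on $[\tau_0,\tau_m]$. Outside this interval $q_k$ is tame by \eqref{centres}, and \eqref{tame} extends the bound. The cloud is therefore tame there as well. By Lemma \ref{kick}(ii), the derivatives of $\zeta(\tau_i)$ with respect to the state at any time are $O((C_0A)^m/\ell)$ on the support. By \eqref{m}, this gives the gradient bound in (b). The statements about the seed follow from \eqref{tame}.

For the mass, call a curve in $U_0$ \emph{full} if it is tangent to $\mathcal C$ and $\xi_1$ runs along it over an interval $[j-\frac1{10},j+\frac1{10}]$, with $j\in\Z$ and $|j|\le R$. Start at time $\tau_0$ from the segments $|\xi_1|\le\frac1{10}$ on which the other coordinates are constant, with
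\[
|w_1|\le\tfrac1{10},\qquad |\xi'|\le\tfrac14,\qquad |w'|\le\tfrac1{8m}.
\]
Since $m^2\vartheta=o(1)$, the constraints on $\xi'$ and $w'$ in $U_0$ persist for $m$ steps. One step sends $\xi_1$ to
\[
2\xi_1-(\xi_1-w_1)+A\varphi(\xi_1)+o(1).
\]
On a full curve, the first two terms add up to at most $3(R+1)$ in absolute value, while $A\varphi$ covers $[-9R,9R]$. The new value of $\xi_1-w_1$ is the old $\xi_1+o(1)$. By \eqref{cone}, the image of a full curve thus contains $2R+1$ full curves, and lengths in $\xi_1$ grow by at most $C_0A$. So a fraction at least $C_0^{-2m}\ge\ell^{\ka/10}$ of each initial segment is in $U_0$ at all times $\tau_i$. By Fubini's theorem, $\mu_k\gtrsim\alpha\,\ell^{\ka/10}m^{-d}(\gamma\ell^2)^d$, which completes (b).

For (c), the position $y$ of a beam particle relative to $q_k$ satisfies $|y_2|\ge|t-t_*|$, and $y_1$ differs from its value at the crossing by $o(|t-t_*|)$. With \eqref{centres} and (b), this proves the claim for $j\ne k$. For cloud $k$, the case $|t-t_*|\ge\ell^{2\ka}$ follows from (b). Otherwise $t\in J_k$, and the cloud lies in $q_k+\mathcal G_k$. If $|t-t_*|\ge4\ell$, the second coordinates give the separation. If $|t-t_*|\le4\ell$, the first coordinates do, since the particle is then within $o(\ell)$ of a sheet.

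\emph{Step 2: the fixed point.} Define new fields
\[
\hat B_k(t,y)=K*\rho_{f^b_k}(t,q_k(t)+y),\qquad \hat P_k=K*\rho_{f^c_k}.
\]
By (b) and \eqref{alpha}, $\|f^c_k\|_{C^\beta}\lesssim\ell^{10d-2}$, so $\hat P_k$ satisfies (K1).

Apply Lemma \ref{beam}(ii) to $f^b_k/\ell$ and to $\nabla_xf^b_k$. It gives $|\hat B_k|\lesssim\ell^{1-6\ka}$ and $|\nabla\hat B_k|\lesssim\ell^{-6\ka}$. It also gives $|\nabla\hat B_k|\lesssim\ell^{2\ka}$ if $t\notin J_k$ or $|y|\ge r/4$. This implies (K1) and (K2). When $|y|>r/2$ and $|y-\tilde y|\ge r/4$, use the bound on $|\hat B_k|$ and $\ell^{1-6\ka}/r\le\ell^{2\ka}$.

For (K3), let $\rho(y)$ be the density of the beam at $q_k(t)+y$, with $t\in J_k$. We have $\rho\lesssim\ell^{a-3\ka}$ everywhere. Indeed, for $|y|\le\ell^{2\ka}$ the relative velocities satisfy $|V_1|\lesssim\ell^{2\ka}$, and for larger $|y|$ we use Lemma \ref{beam}(i).

If $|y|\le L/2$, the crossing time and the crossing velocity differ from $t$ and from the present relative velocity by $O(L)$. The first coordinate of the crossing point differs from $y_1$ by $O(\ell^{1+\ka})$, and the factor $\chi_1$ equals $1$. Hence
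\[
\big|\rho(y)-A\ell^{a-3\ka}\eta_k(t)H(y_1/\ell)\big|\lesssim\ell^{a-2\ka}\qquad(|y|\le L/2).
\]
In this ball, both densities vanish within distance $\ell/10$ of $\mathcal G_k$. The second density generates exactly $F_k$. Since $|\nabla K(z)|\lesssim|z|^{-p}$, on $\mathcal G_k$ we get
\[
|\nabla\hat B_k-\nabla F_k|\lesssim\ell^{a-2\ka}\ell^{-a}+\ell^{a-3\ka}L^{-a}\lesssim\vartheta^2\ell^{-3\ka}.
\]
The same computation with the kernel $K(y-z)-K(-z)$ bounds $\hat B_k(t,y)-\hat B_k(t,0)-F_k(t,y)$ by $C\ell$ times this quantity. Thus (K3) holds.

The $C^1$ bounds in (a) and (b) do not involve $\mathcal N$. By \eqref{pot} and the continuity equation, (K4) holds if $\mathcal N$ is large. So $(B,P)\mapsto(\hat B,\hat P)$ maps $\mathcal K$ into itself. It is continuous, because the centres, the trajectories and the crossing data depend continuously on the fields. The Schauder--Tychonoff theorem gives a fixed point, and there $E=K*\rho_f$.
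\end{proof}

\subsection{Perturbed solutions}\label{s4}

For $\la\ge0$, let $f^\la$ be the solution of \eqref{VR} whose initial datum is that of $f$, except that $\la e_1$ is added to the velocities of the seed. Each beam and each cloud is now transported by the field $E^\la$. Each particle has a reference trajectory $X$ and a perturbed trajectory $X^\la$, and we call $|\delta z|$ its \emph{displacement}. Let $W(t)$ be the largest displacement of any particle up to time $t$.

We say that $\la$ is \emph{good} if $f^\la$ exists on $[0,T]$ and
\begin{equation}\label{good}
W(t_k)\le\ell_k^Q\qquad(k_0\le k\le n).
\end{equation}
The centres $q_k$ and the function $\Lambda$ always refer to the reference solution. The following lemma is proved in the Appendix.

\begin{lem}\label{diff}
Let $g\in C^1_c(\R^{2d})$ satisfy $|g|\le\alpha$ and $|\nabla g|\le\alpha/\epsilon$, with $\epsilon\le1$. Let $\Phi$ be a measure-preserving homeomorphism that moves the points of $\supp g$ by at most $w$, and put $\tilde g=g\circ\Phi^{-1}$. If both supports lie in a fixed ball, then
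\[
\|\tilde g-g\|_\infty\le w\|\nabla g\|_\infty,\qquad \|K*(\rho_{\tilde g}-\rho_g)\|_\infty\lesssim\alpha\,\epsilon^{-a}w .
\]
\end{lem}

\begin{lem}\label{apriori}
If $\la$ is good, then $\|E^\la-E\|_{C^1_x}\le\eps$ and $\|f^\la\|_{C^s}=o(1)$ on $[0,T]$. Moreover, let $\Delta E^b$ be the change in the field of all the beams, and let $\Delta E^c_j$ be the change in the field of cloud $j$. Then
\begin{equation}\label{crude}
|\Delta E^b(t,x)|\le\Lambda(t,x)\,w^b,\qquad |\Delta E^c_j(t,x)|\le\ell_j^{18d}\,w^c_j,
\end{equation}
where $w^b$ and $w^c_j$ are the largest displacements in these groups at time $t$.
\end{lem}

\begin{proof}
At time $0$, the difference $E^\la-E$ is $O(\ell_n)$ in $C^1$. Assume that the first bound holds up to a time $t\in I_k$. We show that it then holds with $\eps/2$.

Continue $E^\la$ after time $t$ by $E$. The resulting field is admissible. At its reference crossing time, a perturbed particle of beam $j$ is within $2\ell_j^Q$ of its reference state, by \eqref{good} and \eqref{tame}. So Lemma \ref{beam} applies to all perturbed beams. These are tame, hence they still satisfy (a).

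First let $j\le k$. Up to time $t$, the perturbed beam $j$ and the perturbed cloud $j$ have gradients at most $\ell_j^{-3M}$. This follows from (a), (b) and tameness, together with Lemma \ref{kick}(ii) and \eqref{m} during the kicks of cloud $k$. By Lemma \ref{diff}, they differ from the reference functions by at most $\ell_j^{Q-3M}$ in $L^\infty$. By interpolation, the difference in $C^\beta$ is
\[
\lesssim\ell_j^{(1-\beta)Q-3M}=\ell_j^{3M}.
\]
By \eqref{pot}, the same bound holds for the difference of the fields in $C^1$.

Now let $j>k$. Then $t\notin J_j$, so the field of beam $j$ is $O(\ell_j^{2\ka})$ in $C^1$ in both solutions. At time $t_j$, the perturbed cloud $j$ has $C^\beta$ norm $O(\ell_j^{10d-2})$; this follows from the previous paragraph, or from the definition if $j=n$. After $t_j$ its particles are tame, by \eqref{centres} and \eqref{good}. So \eqref{tame} shows that this norm at most doubles.

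Summing over $j$ closes the continuity argument. The same estimates bound the $C^s$ norm of beam $j$ by $C\ell_j^{a-s-5\ka}$, and that of cloud $j$ by $C\ell_j^{10d-2}$. The sum is $o(1)$.

By Lemma \ref{diff} and (a), beam $j$ changes by $O(\ell_j^{a-1-5\ka}w^b)$ in $L^\infty$. Lemma \ref{beam}(ii) then gives the first bound in \eqref{crude}. The second follows from Lemma \ref{diff} with $\epsilon=\ell_j^{M+2}$ and from \eqref{alpha}.
\end{proof}

We also need the bound at a distance. Suppose that a particle is at reference distance $D$ from cloud $j$, and that $W(t)=o(D)$. Then
\begin{equation}\label{far}
|\Delta E^c_j(t,X^\la(t))|\lesssim\mu_j\,D^{-p}\sup_{\text{cloud }j}|\delta x(t)| .
\end{equation}
For good $\la$, this applies to every beam particle and every cloud, at all times. Indeed, on $I_k$ we have $W\le\ell_k^Q=o(\ell_{k+1})$, while the distances in (c) are $\gtrsim\ell_{k+1}$. If both the beam and the cloud have index at least $k+2$, this is because $|t-t_*|\ge t_{k+1}-t_{k+2}$. By \eqref{centres}, the bound \eqref{far} also applies on $[0,t_k]$ between two different clouds, if one of them has index at most $k+1$.

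\subsection{Amplification}\label{s5}

Let $D_k$ be the largest displacement in cloud $k$ up to time $t_k$.

\begin{prop}\label{amp}
Let $\la>0$ be good. For $k_0\le k\le n$ the following hold.
\begin{itemize}
\item[(i)] At time $t_k$, the component $\delta v_1$ has the same sign for all particles of cloud $k$, and
\[
|\delta v_1|\ge\ell_k^{\ka/5}D_k,\qquad |\delta v'|\le\eps|\delta v_1| .
\]
Up to time $t_k$, these particles satisfy $|\delta x|\le\ell_k^{\ka/2}D_k$.
\item[(ii)] Up to time $t_k$, the displacements in the clouds $j>k$ are at most $\ell_k^{10d}D_k$.
\item[(iii)] $W(t_k)=D_k$. If $k<n$, then $D_{k+1}\le\ell_k^{15d}D_k$.
\end{itemize}
\end{prop}

\begin{proof}
For $k=n$ the claims hold, with $D_n=\la$. Assume them for $k+1$. Write $\ell=\ell_k$, $r=r_k$, $\mu=\mu_{k+1}$ and $D=D_{k+1}$, and put
\[
Y=\mu D\,r^{-p}\le\ell^{18d}D .
\]
This is the size of the force signal received by cloud $k$. For $t\le t_k$, we consider the largest displacements up to time $t$ in four groups:
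\begin{center}
\begin{tabular}{ll}
$w_0$: all beams and the clouds $j<k$;\qquad & $w_1$: cloud $k$;\\
$w_2$: cloud $k+1$; & $w_3$: the clouds $j\ge k+2$.
\end{tabular}
\end{center}
We compare each particle with its reference trajectory, taking $\ff=(E^\la-E)(t,X^\la)$.

\medskip\noindent\emph{Step 1: the response of the other particles.} The particles of the first group are tame on $[0,t_k]$ in both solutions. By \eqref{crude}, their own fields contribute $o(w_0)$ to $\int|\ff|$, and cloud $k$ contributes at most $\ell^{18d}w_1$.

For cloud $k+1$ we use \eqref{far}. By (c), it contributes $O(\mu w_2\ell_{k+1}^{1-p})$ to $\int|\ff|$ for a beam particle. For a cloud $j<k$, it contributes $O(\mu w_2r_{k-1}^{-p})$. Both factors $\ell_{k+1}^{1-p}$ and $r_{k-1}^{-p}$ are at most $\ell^\nu r^{-p}$, because $2\nu p\le1$ and $(1-\nu)p\ge1+\nu$.

By \eqref{far} and (b), the force difference that the clouds $j\ge k+2$ exert on any other particle is
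\begin{equation}\label{old}
\lesssim\sum_{j\ge k+2}\alpha_j\ell_j^{-p}\,w_3\le\mu\,\ell^{-6d}w_3 .
\end{equation}
Therefore \eqref{tame} yields
\[
w_0\lesssim\ell^\nu r^{-p}\mu\,w_2+\ell^{18d}w_1+\mu\,\ell^{-6d}w_3 .
\]

The clouds $j>k$ are tame on $I_k$, and $\Lambda=\eps$ along their perturbed trajectories. By \eqref{crude} and the induction hypothesis,
\[
w_2\lesssim D+w_0+\ell^{18d}(w_1+w_3),\qquad w_3\lesssim\ell^{10d}D+w_0+\ell^{18d}(w_1+w_2).
\]Since $\mu\le\ell^{20d}$, the three inequalities combine to give
\begin{equation}\label{rest}
w_0\lesssim\ell^\nu Y+\ell^{18d}w_1,\qquad w_2\lesssim D+\ell^{18d}w_1,\qquad w_3\lesssim\ell^{10d}D+\ell^{18d}w_1 .
\end{equation}
We have $\Lambda\lesssim\ell^{-7\ka}$ along cloud $k$. So \eqref{crude}--\eqref{rest} show that, for its particles,
\begin{equation}\label{signal}
\ff=\Delta E^c_{k+1}(t,X^\la)+O\big(\ell^{\nu/2}Y+\ell^{17d}w_1\big),\qquad |\ff|\lesssim Y+\ell^{17d}w_1 .
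\end{equation}

\medskip\noindent\emph{Step 2: reception of the signal.} Cloud $k$ is tame on $[0,\tau_0]$, so $w_1(\tau_0)\lesssim Y$. Up to time $t_{k+1}$, hypothesis (i) and \eqref{far} give $|\Delta E^c_{k+1}|\lesssim\ell^{\ka/2}Y$ on cloud $k$. Hence $w_1(t_{k+1})\lesssim\ell^{\ka/2}Y$.

On $[t_{k+1},\tau_0]$, the particles of cloud $k+1$ satisfy $|\delta\ddot x|\le\eps|\delta x|+O(\ell^{18d}D)$. By (i),
\[
\delta x(t)=(t-t_{k+1})\,\delta v_1(t_{k+1})\,(e_1+o(1))+O(\ell^{\ka/2}D).
\]
By \eqref{centres}, the gradient of $K$ between the two clouds is $\sigma r^{-p}(I-p\,e_1\otimes e_1+o(1))$. Let $\Pi=\int\delta v_1(t_{k+1})\,f^c_{k+1}$. The integrand has a constant sign, so $|\Pi|\ge\ell^{\ka/4}\mu D$. For the same reason, on cloud $k$,
\[
\ff=\sigma(p-1)\,r^{-p}\,\Pi\,(t-t_{k+1})\,(e_1+o(1))+O(\ell^{\ka/2}Y).
\]
Put $h=\tau_0-t_{k+1}\gtrsim k^{-2}$ and $\Xi=\frac16(p-1)r^{-p}|\Pi|h^3$. Then $\Xi\ge\ell^{\ka/3}Y$. Integrating twice, we find
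\begin{equation}\label{input}
\delta x(\tau_0)=\Xi\,(\pm e_1+o(1)),\qquad w_1(\tau_0)\lesssim\Xi/h=o(\gamma\,\Xi).
\end{equation}
The sign is the same for all particles of cloud $k$.

\medskip\noindent\emph{Step 3: the kicks.} For a particle of cloud $k$, let $u_i=(\delta x,\delta v/\gamma)(\tau_i)$. We claim that $u_i\in\mathcal C$, that the sign of $\delta x_1(\tau_i)$ is the same for all particles, and that
\begin{equation}\label{growth}
\tfrac12\,\Xi\,(A/C_0)^i\le|\delta x_1(\tau_i)|\le2\,\Xi\,(C_0A)^i\qquad(0\le i\le m).
\end{equation}
For $i=0$ this is \eqref{input}. Suppose that it holds up to $i$. Lemma \ref{kick}(ii) applies by \eqref{good}, and together with \eqref{signal} it gives $w_1(\tau_{i+1})\lesssim\gamma\,\Xi\,(C_0A)^i$. Hence, by \eqref{m},
\[
\gamma^{-2}\sup_{[\tau_i,\tau_{i+1}]}|\ff|\lesssim\ell^{\ka}\,\Xi+\ell^{17d}\,\Xi\,(C_0A)^i\lesssim\vartheta\,|u_i| .
\]
So $u_{i+1}=\mathcal L_\theta u_i+O(\vartheta|u_i|)$, and \eqref{cone} proves the claim for $i+1$.

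At each step, the size of the transverse components is at most doubled, up to $O(\vartheta|u_i|)$. Their final ratio to $|\delta x_1|$ is therefore at most $(2C_0/A)^m+O(\vartheta)=o(\eps)$. By \eqref{cone}, at time $t_k=\tau_m$ we also have $\frac12\le\delta v_1/(\gamma\,\delta x_1)\le2$. Thus every particle satisfies
\[
\gamma\,\Xi\,(A/C_0)^m\lesssim|\delta v_1(t_k)|\le D_k\lesssim\gamma\,\Xi\,(C_0A)^m,\qquad \sup_{t\le t_k}|\delta x|\lesssim\Xi\,(C_0A)^m .
\]
With \eqref{m}, this proves (i).

It also gives $D_k\ge\ell^{-M}Y\ge\ell^{-M}\alpha_{k+1}\ell_{k+1}^{2d+1}D$. The exponent of $\ell$ in the last expression is
\[
-M+(1+\nu)\Big(\frac{M(1+a)}2+2d+1\Big)\le-18d+2\le-15d ,
\]
so $D\le\ell^{15d}D_k$. Inserting this in \eqref{rest} gives (ii) and (iii).
\end{proof}

\subsection{Conclusion}

We show that some good perturbation reaches the last threshold. By continuous dependence, all small $\la$ are good. Also, every good $\la$ is at most $\ell_n^Q$. Let $\la_n>0$ be the supremum of those $\la$ for which all values in $[0,\la]$ are good.

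The bound on $\nabla E^\la$ in Lemma \ref{apriori} is uniform in good $\la$. Hence $f^{\la_n}$ exists on $[0,T]$, and $\la_n$ is good. By Proposition \ref{amp}(iii),
\[
W(t_{k+1})\le\ell_k^{15d+Q}<\ell_k^{1+Q}=\ell_{k+1}^Q\qquad(k_0\le k<n).
\]
So all the inequalities \eqref{good} with $k>k_0$ are strict at $\la_n$. If the remaining one were strict too, slightly larger values of $\la$ would be good. Therefore
\[
D_{k_0}=\ell_{k_0}^Q\qquad\text{for }\la=\la_n .
\]

Let $\phi$ be a smooth function supported in $\{|x-r_{k_0}e_1|\le r_{k_0}/2,\ |v|\le1\}$. We take $\phi=v_1$ where both inequalities hold with half the right-hand side. Since $|E|=o(r_{k_0})$, cloud $k_0$ lies in this last region in both solutions. All other clouds and all beams miss the support of $\phi$. By Propositions \ref{ref}(b) and \ref{amp}(i),
\begin{equation}\label{sep}
\Big|\int\phi\,\big(f^{\la_n}(T)-f(T)\big)\Big|=\Big|\int\delta v_1(T)\,f^c_{k_0}\Big|\ge\alpha_{k_0}\,\ell_{k_0}^{2d+2+Q}.
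\end{equation}
The right-hand side does not depend on $n$. On the other hand, $\|f^{\la_n}(0)-f(0)\|_\infty\le\alpha_n$.

Now fix $k_0$ so large that the $C^s$ norms in Lemma \ref{apriori} are at most $\delta/2$, and let $n\to\infty$. The two sequences of solutions have a common compact support. They are transported at bounded speed, so they are uniformly H\"older continuous in time as well. Along a subsequence they converge uniformly, and by \eqref{pot} so do their fields. The limits are weak solutions with the same initial datum, and they differ at time $T$ by \eqref{sep}. The conservation laws pass to the uniform limit, because the interaction potential is locally integrable. \qed

\subsection*{Appendix: Proofs of Lemma \ref{diff} and Theorem \ref{thm2}}

\begin{proof}[Proof of Lemma \ref{diff}]
If $z=\Phi(z_0)$ with $z_0\in\supp g$, then $|\tilde g(z)-g(z)|=|g(z_0)-g(z)|\le w\|\nabla g\|_\infty$.

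For any other $z$ we have $\tilde g(z)=0$, and the closed ball $\bar B(z,w)$ is not contained in $\supp g$. Otherwise the map $z_0\mapsto z+z_0-\Phi(z_0)$ would have a fixed point in this ball by Brouwer's theorem, and $z$ would belong to $\Phi(\supp g)$. Hence $|g(z)|\le w\|\nabla g\|_\infty$, which proves the first claim.

For the second, split $K=K_0+K_1$ smoothly at the scale $\epsilon$. Since $\|K_0\|_{L^1}\lesssim\epsilon^{1-a}$, the first claim bounds the contribution of $K_0$ by $C\alpha\epsilon^{-a}w$. The outer part satisfies, for all $y$ and $\tilde y$,
\[
|K_1(y)-K_1(\tilde y)|\lesssim|y-\tilde y|\,\big((\epsilon+|y|)^{-p}+(\epsilon+|\tilde y|)^{-p}\big).
\]
Changing variables by $\Phi$, we see that it contributes at most $Cw\epsilon^{-a}(\|\rho_{|g|}\|_\infty+\|\rho_{|\tilde g|}\|_\infty)\lesssim\alpha\epsilon^{-a}w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $f,\tilde f$ be the two solutions, with fields $E,\tilde E$, and let $g=f-\tilde f$. By \eqref{pot}, $\tilde E$ is Lipschitz in $x$. Its flow is bi-Lipschitz and preserves the measure, so it acts boundedly on $H^{1-a}(\R^{2d})$. We have
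\[
\partial_tg+v\cdot\nabla_xg+\tilde E\cdot\nabla_vg=-\nabla_v\cdot\big((E-\tilde E)f\big).
\]
Let $\psi$ be constant along this flow and equal to a test function $\psi_0$ at time $t$. Then
\[
\int g(t)\,\psi_0=\int_0^t\!\!\int(E-\tilde E)\,f\cdot\nabla_v\psi .
\]
Since $s>a$, the functions $f(t',x,\cdot)$ are uniformly bounded in $H^a(\R^d)$. Therefore
\[
\Big|\int f\,\nabla_v\psi\,dv\Big|\lesssim\|\psi(t',x,\cdot)\|_{H^{1-a}}.
\]
Moreover, $|\hat K(\omega)|\lesssim|\omega|^{a-1}$, which is locally square integrable for $d\ge2$. As $g$ has compact support,
\[
\|E-\tilde E\|_{L^2}\lesssim\|\rho_g\|_{H^{a-1}}\lesssim\|g\|_{H^{a-1}}.
\]
The Cauchy--Schwarz inequality in $x$ and duality now give $\|g(t)\|_{H^{a-1}}\lesssim\int_0^t\|g\|_{H^{a-1}}$. Hence $g=0$.
\end{proof}

\end{document}
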